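\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\af}{\mathfrak a}
\newcommand{\z}{\mathfrak z}
\newcommand{\lf}{\mathfrak l}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sym}{sym}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}
\newenvironment{rmk}{\begin{rem}\em}{\end{rem}}

\begin{document}

\title{Classifying Ends: Ricci-flat Metrics of Cohomogeneity One}
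\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour at infinity of all complete Ricci-flat metrics of
cohomogeneity one under a compact group. Unless it is flat, such a metric has
quadratic curvature decay and is asymptotic to a bundle with flat fibres of
constant size over the cone on a locally homogeneous Einstein space. Conversely,
every model of this kind is realised by a Ricci-flat end. No assumption is made
on the isotropy representation, the holonomy or the volume growth.
\end{abstract}

\maketitle

\section{\bf The Classification Problem and Results}

Let $G$ be a compact connected Lie group, $K$ a closed subgroup, and
$n=\dim G/K$. Fix a bi-invariant inner product $Q$ on $\g$ and an orthogonal
splitting $\g=\kf\oplus\m$. A $G$-invariant metric $\bar g=dt^2+g_t$ on
$I\times G/K$ is given by a curve $g_t$ of $\Ad_K$-invariant inner products on
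$\m$. Define $L$ by $\dot g=2gL$ and let $r$ be the Ricci endomorphism of $g_t$.
Then $\bar g$ is Ricci-flat if and only if (cf \cite{BB}, \cite{EW})
\begin{equation}\label{RF}
\dot L+(\tr L)L=r,\qquad \tr\dot L+\tr L^2=0,\qquad
\tr(L\circ\ad_{\m}X)=0\quad(X\in\m).
\end{equation}

Dancer and Wang \cite{DW1}, \cite{DW2}, \cite{DW3} treat (\ref{RF}) as a
constrained Hamiltonian system. For multiplicity free isotropy representations,
and under some further hypotheses, they find the orbits $G/K$ for which an
exponential polynomial superpotential yields a first order subsystem. Such
subsystems are sought because they lead to complete metrics whose asymptotics
can be read off, as in \cite{BGGG} and \cite{CGLP}. But they are rare, and even
when present they capture only some of the solutions. One is left with the
question of what the complete solutions of the full system look like.

The known examples are asymptotically conical (AC), or else asymptotically
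locally conical (ALC), which means that some circles keep a finite length while
the remaining directions form a cone. We shall show that, suitably interpreted,
there is no other possibility, for any principal orbit.

By a {\it Ricci-flat end} we mean a solution of (\ref{RF}) on $(0,\infty)$. No
condition is imposed at $t=0$. A {\it conical datum} for $G/K$ consists of
\begin{enumerate}
\item[(i)] an $\Ad_K$-invariant abelian subalgebra $\af\subset\m$ commuting with
$\kf$, whose $Q$-orthogonal complement $\p$ in $\m$ has dimension $m\geq2$,
\item[(ii)] an $\Ad_K$-invariant inner product $g_{\af}$ on $\af$,
\item[(iii)] an inner product $\beta_\infty$ on $\p$, invariant under $\Ad_K$
and $\ad\af$, which is Einstein with constant $m-1$ on the locally homogeneous
space of the pair $(\g,\h)$, where $\h=\kf\oplus\af$.
\end{enumerate}
We allow $\af=0$, and we do not ask that $\exp\af$ be closed. Its closure is a
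torus, denoted by $T$. The {\it model metric} of the datum is
\begin{equation}\label{model}
\bar g_\infty=dt^2+t^2\beta_\infty+g_{\af}.
\end{equation}

\begin{thm}\label{main}
Suppose that $G/K$ is not a torus, and let $\bar g$ be a Ricci-flat end. Then
$|\Rm(\bar g)|=O(t^{-2})$, and there is a unique conical datum such that
$$|\bar g-\bar g_\infty|_{\bar g_\infty}\longrightarrow0
\qquad\mbox{as }t\to\infty.$$
\end{thm}

\begin{thm}\label{converse}
Every conical datum arises in this way from a Ricci-flat end.
\end{thm}

Thus a non-toral $G/K$ carries a Ricci-flat end exactly when $G/K$, or one of
its local quotients by an abelian algebra $\af$ as in (i), carries an invariant
Einstein metric of positive scalar curvature. For complete manifolds we obtain

\begin{cor}\label{complete}
Let $M$ be a complete, connected, non-flat Ricci-flat manifold on which a
compact connected Lie group $G$ acts isometrically with cohomogeneity one and
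principal orbit $G/K$. Then $M$ is asymptotic to the model $($\ref{model}$)$ of
a conical datum. Moreover,
\begin{enumerate}
\item the curvature of $M$ decays quadratically,
\item ${\rm vol}\,B(x,R)/R^{m+1}$ tends to a positive limit, where $m\geq2$ is
an integer,
\item $M$ has a unique tangent cone at infinity, which is a metric cone over
$G/KT$,
\item if $\kf$ fixes no nonzero vector of $\m$, then $M$ has Euclidean volume
growth and is asymptotic to the cone over an invariant Einstein metric on $G/K$.
\end{enumerate}
\end{cor}

\begin{rmk}
(a) If $G/K$ is a torus, then $r=0$ and the ends are the classical Kasner
solutions. These close up smoothly only when they are flat.

(b) Non-closed $\af$ do occur. Divide the product of $\R$ and the Eguchi-Hanson
space by a translation composed with a central element of $U(2)$ of infinite
order. The quotient has quartic volume growth and a three-dimensional tangent
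cone.

(c) Compactness of $G$ is essential. There are hyperk\"ahler ends with
Heisenberg symmetry and volume growth $R^{4/3}$ (cf \cite{SZ}).

(d) We do not decide which ends extend smoothly over a singular orbit, and we
claim no rate of convergence in Theorem \ref{main}.
\end{rmk}

As far as we know, asymptotics for (\ref{RF}) had previously been obtained only
for particular orbits or particular families of solutions. B\"ohm \cite{Bo1}
introduced a Lyapunov function and used it to prove convergence to a cone for
his examples, and in \cite{Bo2} he found obstructions to existence. Further
orbits are treated in \cite{Wi} and \cite{Chi}, and metrics of holonomy $G_2$ in
\cite{FHN1} and \cite{FHN2}. Without symmetry, uniqueness of the tangent cone is
known under Euclidean volume growth when one tangent cone has a smooth link
\cite{CT}, \cite{CM}, and collapsed ends are understood for hyperk\"ahler
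four-manifolds of finite energy \cite{Mi}, \cite{SZ}. The main difficulty here
is that collapse is allowed. A priori the short directions could change
infinitely often, or grow at fractional rates.

Two ideas are borrowed from homogeneous geometry. One is the use of the gap
theorem of B\"ohm, Lafuente and Simon \cite{BLS} in a blow-up argument. The
other is that the short directions of a homogeneous metric of bounded curvature
are toral \cite{BWZ}, \cite{Pe}, which we need in a quantitative form. Results
parallel to ours for ancient homogeneous Ricci flows are in \cite{BLS} and
\cite{KPS}.

\section{\bf Overview and Curvature Decay}

In Sections 2 to 5 we fix a Ricci-flat end and assume that $G/K$ is not a torus.
Put $\tau=\log t$, denote $d/d\tau$ by a prime, and set
$$\gamma=t^{-2}g,\qquad \Lambda=tL,\qquad h=\tr\Lambda,\qquad \rho=t^2r.$$
Then $\rho$ is the Ricci endomorphism of $\gamma$, and (\ref{RF}) gives
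\begin{equation}\label{resc}
\gamma'=2\gamma(\Lambda-1),\qquad \Lambda'=\rho-(h-1)\Lambda,\qquad
h'=h-|\Lambda|^2.
\end{equation}
Norms of endomorphisms are taken with respect to $\gamma$. For a subspace
$E\subset\m$ let $v_E$ be the $g$-volume of a $Q$-orthonormal basis of $E$, and
let $P_E$ be the $g$-orthogonal projection onto $E$. Put $v=v_{\m}$ and
$$\LL f=f''+(h-1)f'=\frac tv\Big(\frac vt f'\Big)'.$$
If $E$ is fixed, then $P_E'=2P_E\Lambda(1-P_E)$, and therefore
\begin{equation}\label{vol}
(\log v_E)'=\tr(\Lambda P_E),\qquad
\LL\log v_E=\tr(\rho P_E)+2|(1-P_E)\Lambda P_E|^2.
\end{equation}

The proof proceeds as follows. In this section we bound the curvature and
diameter of $\gamma$. Section 3 turns a Ricci bound into bounds on structure
constants. In Section 4 we show that a direction which is short enough at one
time stays short for ever, and this produces $\af$. In Section 5 the directions
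in $\af$ are shown to decouple at an exponential rate in $\tau$, after which the
{\L}ojasiewicz inequality gives convergence. Theorem \ref{converse} is proved in
Section 6. Below, $C$ and $\delta$ are positive constants, independent of $t$,
which may change from line to line, and $K_0$ is the identity component of $K$.

\begin{prop}\label{decay}
For $t\geq2$ the quantities $t^2|\Rm(\bar g)|$, $|\Lambda|$, $|\Lambda'|$,
$|\Lambda''|$, $|\rho|$ and ${\rm diam}(G/K_0,\gamma)$ are bounded.
\end{prop}

\begin{proof}
The mean curvature satisfies $(\tr L)^{\displaystyle\cdot}=-|L|^2\leq-(\tr L)^2/n$
on $(0,\infty)$. Hence $0\leq\tr L\leq n/t$ and $\int_t^\infty|L|^2\leq n/t$.

Let $u=|\Rm(\bar g)|^{1/2}+|L|$, and suppose that $T_\nu u(T_\nu)\to\infty$ with
$T_\nu\geq1$. Let $t_\nu\in[T_\nu/2,2T_\nu]$ maximise the product of $u$ and the
distance to the endpoints, and rescale $\bar g$ so that $u(t_\nu)=1$. After
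rescaling, $t_\nu\to\infty$ and $u\leq2$ for $|t-t_\nu|\leq2$. The interior
estimates for Einstein metrics, which need no bound on the injectivity radius,
then bound $|\nabla\Rm(\bar g)|$ for $|t-t_\nu|\leq1$. The Riccati equation
$\dot L+L^2=-\Rm(\cdot,\partial_t)\partial_t$ bounds $\dot L$ and $\ddot L$
there. Since the integral of $|L|^2$ over this interval tends to zero, $L$ and
$\dot L$ tend to zero at $t_\nu$. So do $\Rm(\cdot,\partial_t)\partial_t$ and,
by (\ref{RF}), $r$.

The gap theorem of \cite{BLS} states that $|\Rm|\leq C(n)|\ric|$ on every
homogeneous $n$-manifold. So the curvature of the orbit tends to zero, and by
the Gauss equation so does the tangential part of $\Rm(\bar g)$. The remaining
part is $\omega=d^\nabla L$, whose covariant derivative along the orbit is
bounded. Integrating by parts over the compact homogeneous orbit gives
$|\omega|^2\leq C|L|\to0$. This contradicts $u(t_\nu)=1$.

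Thus $tu$ is bounded. The interior estimates now give
$|\nabla\Rm(\bar g)|\leq Ct^{-3}$, and the bounds on $\Lambda'$, $\Lambda''$ and
$\rho$ follow from the Riccati equation and (\ref{resc}).

For the diameter, join two copies of $[1,\infty)\times G/K$ by a compact neck.
The result is complete, and Ricci-flat outside a compact set. On such a
manifold, given $\mu>0$, any subset of a ball $B(x_0,R)$ is covered by balls of
radius $\mu R$ centred in the subset, with their number bounded independently of
$R$ \cite{Liu}. (For a complete Ricci-flat manifold this is just the
Bishop-Gromov inequality.) So the orbit at time $t$ is covered by a bounded
number of balls of radius $t/2$. Because $|L|\leq C/t$, each of them meets the
orbit in a set of diameter at most $Ct$ for $g_t$. The orbit is connected, so
$(G/K,\gamma)$ has bounded diameter, and so has its finite cover $G/K_0$.
\end{proof}

\section{\bf Homogeneous Metrics with Bounded Ricci Curvature}

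In this section $\gamma$ is any $\ad\kf$-invariant inner product on $\m$ with
$|\ric(\gamma)|\leq C_0$. Choose a $Q$-orthonormal eigenbasis $e_i$ of $\gamma$,
with eigenvalues $x_1\leq\dots\leq x_n$. Put $c_{ijl}=Q([e_i,e_j],e_l)$, which
is totally skew, and $\kappa_i=\sum_Y|[Y,e_i]|_Q^2$, where $Y$ runs over a
$Q$-orthonormal basis of $\kf$. By \cite[7.38]{Be} the diagonal entries of the
Ricci endomorphism are
\begin{equation}\label{ricci}
\rho_i=\frac{\kappa_i}{x_i}+\frac12\sum_{j<l}c_{ijl}^2\,
\frac{x_i^2-(x_j-x_l)^2}{x_ix_jx_l}.
\end{equation}

\begin{lemma}\label{struct}
We have $\kappa_i\leq Cx_i$, and $c_{ijl}^2(x_l-x_j+x_i)\leq Cx_ix_j$ for
$i<j<l$. In particular $c_{ijl}^2\leq Cx_j$, and
$c_{ijl}^2\leq Cx_ix_j/x_l$ if $x_l\geq2x_j$.
\end{lemma}

\begin{proof}
For $i<j<l$ let $A_{ijl}=c_{ijl}^2(x_l-x_j+x_i)/(x_ix_j)$. On factorising the
numerators in (\ref{ricci}), we see that this triple contributes between
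$\frac12A_{ijl}$ and $A_{ijl}$ to $\rho_l$. Its contributions to $\rho_i$ and
$\rho_j$ are at most $A_{ijl}$ in absolute value. Descending induction on $l$
now bounds $\kappa_l/x_l$ and all the $A_{ijl}$.
\end{proof}

\begin{lemma}\label{short}
Given $c_0>0$ there are $\epsilon_0>0$ and $C$ with the following property.
Suppose that $x_q\leq\epsilon_0$, and that either $q=n$ or $x_{q+1}\geq c_0$.
Then for $i,j\leq q$
$$[\kf,e_i]=0,\qquad |[e_i,e_j]|_Q\leq C\sqrt{x_ix_j},\qquad
\rho_1+\dots+\rho_q\leq Cx_q.$$
\end{lemma}

\begin{proof}
All norms here are those of $Q$. The span of $e_1,\dots,e_q$ is a $\kf$-module
on which the Casimir operator has trace at most $C\epsilon_0$. The nonzero
eigenvalues of the Casimir operator on $\m$ are bounded below, so the module is
trivial when $\epsilon_0$ is small. In particular $[e_i,e_j]\in\m$.

We claim that for each $\theta>0$ there is $C_\theta$ such that
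\begin{equation}\label{triple}
|Q([Y,Y'],X)|\leq\theta\,|[Y,Y']|+C_\theta\,|[X,Y]|\,|[X,Y']|
\end{equation}
whenever $X,Y,Y'\in\g$ and $|X|=1$. We may conjugate $X$ into a fixed Cartan
subalgebra. By compactness it is enough to treat $X$ near a given element $X_0$
of that subalgebra. So assume $|X-X_0|\leq\theta$, and
$|\alpha(X)|\geq\frac12|\alpha(X_0)|$ for every root $\alpha$. The contribution
of $X-X_0$ is bounded by the first term. Next, $Q([X_0,Y],Y')$ involves only the
root spaces with $\alpha(X_0)\neq0$, and on these $\ad X$ has a bounded inverse.
This proves (\ref{triple}).

Let $u_{ij}=|[e_i,e_j]|$ for $i,j\leq q$. Lemma \ref{struct} gives
$u_{ij}\leq C\sqrt{\epsilon_0}$ and
$u_{ij}\leq C\sqrt{x_ix_j}+\sum_{l\leq q}|c_{ijl}|$. Applying (\ref{triple})
with $\theta=1/(2n)$, we get
$$u_{ij}\leq C\sqrt{x_ix_j}+C\sum_{l\leq q}u_{il}u_{jl}.$$
If $\epsilon_0$ is small, maximising over $j$ shows that
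$\max_ju_{ij}\leq C\sqrt{x_i}$. Substituting this back gives
$u_{ij}\leq C\sqrt{x_ix_j}$.

Finally, consider the contribution of a triple $i<j<l$ to
$\rho_1+\dots+\rho_q$. If only $i\leq q$, it is at most
$c_{ijl}^2x_i/(2x_jx_l)\leq Cx_q$. If $j\leq q<l$, it equals
$c_{ijl}^2(x_i+x_j-x_l)/(x_ix_j)\leq0$. If $l\leq q$, it equals
$$c_{ijl}^2\,\frac{4x_ix_j-(x_l-x_i-x_j)^2}{2x_ix_jx_l}
\leq\frac{2u_{ij}^2}{x_l}\leq Cx_q.\qedhere$$
\end{proof}

The centre of $\g$ needs separate care. Let $\z$ be its intersection with $\m$,
and write $\m=\m_1\oplus\z$ orthogonally for $Q$. The map $\Theta_\lambda$ which
is $\lambda$ times the identity on $\z$, and the identity on $\z^\perp$, is an
automorphism of $\g$ fixing $\kf$. Hence $\gamma^\lambda=\Theta_\lambda^*\gamma$
satisfies the same Ricci bound as $\gamma$, and both lemmas apply to it with the
same constants. Note that $\gamma^\lambda\to\gamma|_{\m_1}\oplus0$ as
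$\lambda\to0$.

\section{\bf The Collapsing Directions}

We return to the end, with $t\geq2$. Let $y_1\leq\dots\leq y_{n_1}$ be the
eigenvalues of $\gamma|_{\m_1}$ with respect to $Q$.

\begin{prop}\label{upper}
The $y_i$ are bounded above. Also $n_1\geq2$, and $y_{n_1-1}$ is bounded away
from zero.
\end{prop}

\begin{proof}
Given a sequence of times, we work with the corresponding metrics
$\gamma^\lambda$, where $\lambda$ is so small that their restrictions to $\z$
tend to zero. We use the notation of Section 3 for these metrics. After passing
to a subsequence, the $e_i$ converge and each $x_i$ has a limit in $[0,\infty]$.

If the second assertion fails, we can arrange that $x_{n-1}\to0$. By Lemma
\ref{struct} all the $c_{ijl}$ vanish in the limit, and $\kf$ acts trivially on
a hyperplane of $\m$, hence on $\m$. Then $\m$ is central and $G/K$ is a torus,
which we have excluded.

Suppose now that $x_n\to\infty$. Call $i$ {\it long} if $x_i\to\infty$ and {\it
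short} if $x_i\to0$. Let $\pi$ be the adjoint representation on $\g$ or on
${\rm End}\,\g$, and let $w$ be a vector fixed by $\kf$. The map
$\zeta K_0\mapsto\pi(\zeta)w$ has a differential of constant norm, which does
not depend on $\lambda$. So the diameter bound gives
\begin{equation}\label{osc}
|\pi(\zeta)w-w|^2\leq C\sum_i\frac{|\pi(e_i)w|^2}{x_i}
\qquad\mbox{for all }\zeta\in G.
\end{equation}
First let $w$ be the $Q$-orthogonal projection onto the span of the long $e_l$.
The terms in (\ref{osc}) with $i$ long tend to zero. The others are sums of
terms $c_{ijl}^2/x_i$ with $l$ long and $j$ not long, and these are at most
$Cx_j/x_l\to0$. Hence the limit $\Pi$ of these projections is $\Ad_G$-invariant,
and its image is an ideal $\lf\neq0$. This ideal is orthogonal to $\kf$ and to
$\z$, so it is semisimple and commutes with $\kf$.

Put $Y_i=\Pi e_i/\sqrt{x_i}\in\lf$. If $i$ is not short, then $Y_i\to0$. If $i$
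and $j$ are short, then
$$[Y_i,Y_j]=\sum_l\frac{c_{ijl}}{\sqrt{x_ix_j}}\,\Pi e_l\longrightarrow0.$$
Indeed, the coefficients are bounded by Lemma \ref{short}. For long $l$ they
tend to zero by Lemma \ref{struct}, and for the other $l$ we have $\Pi e_l\to0$.
We can therefore choose unit vectors $w\in\lf$ with $[Y_i,w]\to0$ for all $i$.
If all the $Y_i$ tend to zero, any $w$ will do. Otherwise, pass to a subsequence
on which some $|Y_j|$ is bounded below and take $w=Y_j/|Y_j|$. By (\ref{osc}), a
limit of these vectors is a nonzero central element of $\lf$. This is a
contradiction.
\end{proof}

Let $m\geq2$ be the number of indices $i$ with $\inf_ty_i>0$. Put $k=n_1-m$, and
set $y_0=0$. Let $E(\tau)\subset\m_1$ be spanned by eigenvectors for the $m$
largest $y_i$, and let $P=P_{E(\tau)}$.

\begin{prop}\label{trap}
The ratio $v/t^m$ is bounded above and away from zero. As $\tau\to\infty$ we
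have $y_k\to0$, $|\Lambda-P|\to0$ and $|\rho-(m-1)P|\to0$.
\end{prop}

\begin{proof}
The function $w=v_{E(\tau)}$ is the maximum of $v_E$ over all $m$-planes
$E\subset\m_1$. It is locally Lipschitz, and $(\log w)'=\tr(\Lambda P)$ almost
everywhere. By Proposition \ref{upper} and the choice of $m$, the function
$\log w-m\tau$ is bounded. Put $\psi=\log v-\log w$. From (\ref{resc}),
$$|\Lambda-P|^2=|\Lambda|^2-2\tr(\Lambda P)+m=\psi'-h'-(\log w-m\tau)'.$$
So, uniformly in $\tau_0\leq\tau_1$,
\begin{equation}\label{energy}
\int_{\tau_0}^{\tau_1}|\Lambda-P|^2\,d\tau=\psi(\tau_1)-\psi(\tau_0)+O(1).
\end{equation}
In particular $\psi(\tau_1)\geq\psi(\tau_0)-C$. As $m\geq2$, it follows that
\begin{equation}\label{growth}
(v/t)(\tau_1)\geq\delta\,e^{\tau_1-\tau_0}\,(v/t)(\tau_0).
\end{equation}

Let $\epsilon_0$ be given by Lemma \ref{short} for $c_0=\frac12\inf y_{k+1}$,
and consider an interval $[\tau_0,\tau_1]$ on which $y_k<\epsilon_0<c_0$. On it
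$E(\tau)$ and $\psi$ are smooth. At each time $\log w$ is touched from below by
$\log v_E$ for a fixed plane $E$, so (\ref{vol}) gives
$\LL\psi\leq\tr(\rho(1-P))$. Apply Lemma \ref{short} to $\gamma^\lambda$ with
$q=n-m$, and let $\lambda\to0$. The top $m$-dimensional eigenspace of
$\gamma^\lambda$ tends to $E(\tau)$, and so does its image under
$\Theta_\lambda$. We obtain
$$\LL\psi\leq\tr(\rho(1-P))\leq Cy_k.$$
Since $\psi'$ is bounded, integrating this with the help of (\ref{growth}) gives
$$\psi'(\tau)\leq Ce^{\tau_0-\tau}+C\int_{\tau_0}^\tau e^{s-\tau}y_k(s)\,ds.$$
Integrate once more and use (\ref{energy}). The result is
\begin{equation}\label{dissip}
\int_{\tau_0}^{\tau_1}|\Lambda-P|^2\,d\tau\leq
C+C\int_{\tau_0}^{\tau_1}y_k\,d\tau,
\end{equation}
where $C$ does not depend on the interval, and need not be changed if we
decrease $\epsilon_0$.

Suppose $k>0$. Eigenvectors for $y_k$ are $\gamma$-orthogonal to $E(\tau)$, so
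almost everywhere
$$(\log y_k)'\leq-2+2|\Lambda-P|\leq-1+|\Lambda-P|^2.$$
Take $\epsilon_0$ so small that $C\epsilon_0\leq\frac12$ in (\ref{dissip}). Then
$y_k(\tau_1)\leq Cy_k(\tau_0)e^{-(\tau_1-\tau_0)/2}$. Since $\inf y_k=0$, we may
choose $\tau_0$ with $Cy_k(\tau_0)<\epsilon_0$. Then $y_k$ never reaches
$\epsilon_0$ again, and it decays exponentially. For every value of $k$ we now
conclude from (\ref{dissip}) that $|\Lambda-P|^2$ is integrable, and from
(\ref{energy}) that $\psi$ is bounded. This proves the assertion about $v$.

The operator $\nabla X=X'+\Lambda X$ is a metric connection for $g$. There is a
uniform gap between $y_k$ and $y_{k+1}$. Hence $E(\tau)$ moves with bounded
$Q$-speed in the direction of the remaining eigenvectors in $\m_1$, whose
$\gamma$-length is at most $\sqrt{y_k}$. So
\begin{equation}\label{slow}
|\nabla P|\leq C|\Lambda-P|+C\sqrt{y_k}.
\end{equation}
The integrable function $|\Lambda-P|^2$ therefore has bounded derivative, and so
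it tends to zero. By (\ref{slow}), $\nabla P\to0$. Since $\nabla^2\Lambda$ is
bounded, it follows that $\Lambda'=\nabla\Lambda\to0$. Finally,
$\rho=\Lambda'+(h-1)\Lambda$.
\end{proof}

\begin{prop}\label{fibre}
There is an $\Ad_K$-invariant abelian subalgebra $\af\subset\m$ of codimension
$m$, commuting with $\kf$, with the following properties. Let $\p$ be its
$Q$-orthogonal complement in $\m$. Then
\begin{enumerate}
\item $|P_{\p}-P|\to0$ and $|P_{\af}-(1-P)|\to0$,
\item $\gamma|_{\p}$ is uniformly equivalent to $Q|_{\p}$,
\item $g|_{\af}$ converges to an inner product $g_{\af}$.
\end{enumerate}
\end{prop}

\begin{proof}
A constant vector $X\in\m$ satisfies $\nabla X=\Lambda X$. By (\ref{slow}) there
is a $g$-orthonormal frame, adapted to $P$, whose connection matrix tends to
zero. In this frame the equation reads $X'=({\rm diag}(I_m,0)+o(1))X$. By the
roughness of exponential dichotomies \cite{Co}, the solutions of such a system
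with growth $e^{o(\tau)}$ form a subspace $\af$ of codimension $m$. This
subspace becomes asymptotic to $\ker P$. Any fixed complement becomes asymptotic
to the image of $P$, and grows uniformly like $e^{\tau+o(\tau)}$. This gives
(1). The subspace $\af$ is $\Ad_K$-invariant because it is defined by a growth
condition.

Now $\gamma\to0$ on $\af$, whereas $\gamma|_{\m_1}$ has $m$ eigenvalues bounded
below. So $\m_1+\af=\m$, and $\gamma\leq CQ$ on $\m$ by Proposition \ref{upper}.
It also follows that exactly $n-m$ eigenvalues of $\gamma$ tend to zero, that
the others are bounded below, and that the span of the first $n-m$ eigenvectors
tends to $\af$. This gives (2). By Lemma \ref{short}, $\af$ is abelian and
commutes with $\kf$. Consequently $[\af,\m]\subset\p$.

Let $\xi\in\m$ be a $\gamma$-unit vector commuting with $\kf$, and let $X_i$ be
a $\gamma$-orthonormal basis. Then \cite[7.38]{Be} can be written as
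\begin{equation}\label{ricxi}
\ric(\xi,\xi)=-|\sym\ad\xi|^2+\frac14\sum_{i,j}\gamma([X_i,X_j]_{\m},\xi)^2,
\end{equation}
where $\sym$ is the $\gamma$-symmetric part on $\m$. Let $\alpha$ be a $Q$-unit
covector on $\m$ annihilating $\p$, and let $\xi$ be the unit normal to
$\ker\alpha$. By (1), $|\alpha|_\gamma=t|\alpha|_g=t^{1+o(1)}$. The number
$\alpha([X,Y]_{\m})$ depends only on the $\p$-components of $X$ and $Y$. So the
sum in (\ref{ricxi}) is $O(|\alpha|_\gamma^{-2})$. Since
$|\alpha|_g=v_{\ker\alpha}/v$, formula (\ref{vol}) gives
$$\LL\log|\alpha|_g\geq-\ric(\xi,\xi)\geq-Ce^{-\tau}.$$
By (\ref{growth}) we get $(\log|\alpha|_g)'\geq-Ce^{-\tau/2}$, uniformly in
$\alpha$. Hence the $|\alpha|_g$ have a uniform positive lower bound, and each
has a limit in $(0,\infty]$. But the determinant of $g^{-1}$ on the annihilator
of $\p$ equals $(v_{\p}/v)^2$, which is bounded by (2) and Proposition
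\ref{trap}. So all these limits are finite. Together with (1), this proves (3).
\end{proof}

\section{\bf Convergence of the Conical Directions}

It remains to show that $\beta=\gamma|_{\p}$ converges to an Einstein metric.
Choose a $\gamma$-orthonormal basis $\xi_a$ of the $\gamma$-orthogonal
complement of $\p$, and write
$$\xi_a=Z_a+V_a,\qquad Z_a\in\af,\quad V_a\in\p,\qquad
\alpha_a=\gamma(\xi_a,\cdot).$$
All of these are fixed by $\kf$, and the $\alpha_a$ are the basis dual to the
$Z_a$, extended by zero on $\p$. By Proposition \ref{fibre}, the $Z_a/t$ form a
uniformly nondegenerate basis of $\af$ with respect to $Q$. Also
$|\alpha_a|_Q=O(1/t)$, and $|V|^2:=\sum|V_a|_\beta^2\to0$.

A subscript $\p$ on a vector denotes $Q$-orthogonal projection. Write
$X\cdot\beta=\beta([X,\cdot]_{\p},\cdot)+\beta(\cdot,[X,\cdot]_{\p})$, and put
$$s_a=\tfrac12(Z_a\cdot\beta+V_a\cdot\beta),\qquad
F_{ab}=[Z_a,V_b]-[Z_b,V_a]+[V_a,V_b]_{\p},$$
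and $\sigma^2=\sum|s_a|^2+\sum|F_{ab}|^2$. Let $B$ be the Killing form of $\g$.
For a $\beta$-orthonormal basis $p_i$ of $\p$, define
$$S_{\p}(\beta)=-\tfrac12\sum B(p_i,p_i)
-\tfrac14\sum\big|[p_i,p_j]_{\p}\big|_\beta^2.$$
If $\beta$ is $\ad\h$-invariant, this is the scalar curvature of the locally
homogeneous space $(\g,\h,\beta)$. Its gradient among such metrics is
$-\ric(\beta)$.

\begin{lemma}\label{scal}
The scalar curvature of $\gamma$ is
$$S(\gamma)=S_{\p}(\beta)-\sum|s_a|^2-\tfrac14\sum|F_{ab}|^2
+\mathcal R(\beta,V,s,F,\alpha),$$
where $\mathcal R$ is a fixed analytic function which vanishes when $\alpha=0$.
Along the end, $\sigma$ is bounded and $\ric(\xi_a,\xi_a)=O(\sigma^2+t^{-2})$.
\end{lemma}

\begin{proof}
Since $\xi_a$ commutes with $\kf$, the formula \cite[7.39]{Be} for $S$ can be
arranged as
$$S=-\tfrac12\sum B(p_i,p_i)-\tfrac14\sum\big|[p_i,p_j]_{\m}\big|^2
-\sum|\sym\ad\xi_a|^2+\tfrac14\sum\big|[\xi_a,\xi_b]\big|^2.$$
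The orthogonal decomposition of a vector $X\in\m$ is
$$X=\Big(X_{\p}-\sum\alpha_c(X)V_c\Big)+\sum\alpha_c(X)\xi_c.$$
For $X\in\p$ we have $\alpha_c([\xi_a,X])=\alpha_c([V_a,X])$, and likewise
$\alpha_c([\xi_a,\xi_b])=\alpha_c([V_a,V_b])$. So we may discard the terms
containing $\alpha$ at the cost of errors which depend only on $\beta$, $V$ and
$\alpha$, and which vanish with $\alpha$. Modulo such errors,
$[\xi_a,\xi_b]=F_{ab}$, and $\sym\ad\xi_a$ has diagonal blocks $s_a$ and $0$ and
off-diagonal block $\xi_b\mapsto\frac12F_{ab}$. The formula follows. The last
sentence follows from (\ref{ricxi}), in which the sum is $O(t^{-2})$, and the
bound on $\rho$.
\end{proof}

Let a bar denote the average over $\Ad_T$ of a form on $\p$. As $s_a$ and $V_a$
are bounded, so is $Z_a\cdot\beta$. Therefore
\begin{equation}\label{avg}
\beta-\bar\beta=O(1/t).
\end{equation}

\begin{lemma}\label{vary}
We have
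\begin{gather}
\sum\ric(\xi_a,V_a)\leq-\tfrac18\sigma^2+C|V|^4+C/t,\label{sign}\\
\overline{\ric(\gamma)|_{\p}}=\ric(\bar\beta)+O(|V|+1/t).\label{base}
\end{gather}
\end{lemma}

\begin{proof}
Fix $t$. Keep the $Z_a$, and hence the $\alpha_a$, fixed, and vary $\beta$ and
$V$. This gives a variation of $\gamma$ if we require the vectors $Z_a+V_a$ to
stay orthonormal and orthogonal to $\p$. Denote its derivative by $\partial$.
From $\partial S=-\langle\ric,\partial\gamma\rangle$ we get
$$\partial S=-\langle\ric(\gamma)|_{\p},\partial\beta\rangle
+2\sum\ric(\xi_a,\partial V_a).$$
If $\partial\beta$, $\partial V$, $\partial s$ and $\partial F$ are bounded,
then $\partial\mathcal R=O(1/t)$.

First take $\partial\beta=\beta-\bar\beta$ and $\partial V=V$. Since
$Z_a\cdot\bar\beta=0$, we have $\partial s_a=s_a+O(1/t)$ by (\ref{avg}). Also
$\partial F_{ab}=F_{ab}+[V_a,V_b]_{\p}$. Lemma \ref{scal} now gives
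$$\sum\ric(\xi_a,V_a)=-\sum|s_a|^2
-\tfrac14\sum\langle F_{ab},F_{ab}+[V_a,V_b]_{\p}\rangle+O(1/t).$$
This implies (\ref{sign}), and in particular
\begin{equation}\label{sigma}
\sigma^2\leq C|V|+C/t.
\end{equation}

Next let $\partial\beta$ be any $\ad\h$-invariant form of unit norm, and let
$\partial V=0$. Then $\partial s_a=O(|V|)$ and $\partial F=0$. So
$\partial S=\partial S_{\p}+O(\sigma^2+|V|+1/t)$. With (\ref{avg}) and
(\ref{sigma}), this gives (\ref{base}).
\end{proof}

\begin{prop}\label{decouple}
The quantities $|V|$, $\sigma$, $|(1-P_{\p})\Lambda P_{\p}|$ and
$h-\tr(\Lambda P_{\p})$ are all $O(e^{-\delta\tau})$.
\end{prop}

\begin{proof}
The Gram matrix of the $Z_a$ is $\delta_{ab}+\beta(V_a,V_b)$. Hence
$$\phi:=\log\frac{v_{\af}v_{\p}}{v}
=\tfrac12\log\det\big(\delta_{ab}+\beta(V_a,V_b)\big)
=\big(\tfrac12+o(1)\big)|V|^2.$$
Since $\rho-(m-1)P_{\p}\to0$ and $Z_a=\xi_a-V_a$, we have
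$$\tr(\rho P_{\af})=\sum\ric(\xi_a,\xi_a)-2\sum\ric(\xi_a,V_a)
+(m-1+o(1))|V|^2.$$
The first sum is $\tr(\rho(1-P_{\p}))$. So (\ref{vol}) and (\ref{sign}) give,
for large $\tau$,
\begin{equation}\label{phi}
\LL\phi\geq\phi+2|(1-P_{\p})\Lambda P_{\p}|^2-Ce^{-\tau}.
\end{equation}
Now $\phi\to0$, and $\LL e^{-\tau/2}\leq\frac14e^{-\tau/2}$ once $h\geq1$. The
maximum principle therefore yields $\phi\leq Ce^{-\tau/2}$. This bounds $|V|$,
and by (\ref{sigma}) it bounds $\sigma$.

Integrate (\ref{phi}) against a cut-off function supported in
$[\tau-2,\tau+2]$. We find that the integral of $|(1-P_{\p})\Lambda P_{\p}|^2$
over $[\tau-1,\tau+1]$ is $O(e^{-\tau/2})$. The integrand has bounded
derivative, so it decays exponentially.

Lastly, let $\chi=\log(v/v_{\p})$, so that $\chi'=h-\tr(\Lambda P_{\p})$. By
(\ref{vol}) and Lemma \ref{scal} we have $\LL\chi=O(e^{-\delta\tau})$, and then
(\ref{growth}) gives $\chi'=O(e^{-\delta\tau})$.
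\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\beta'=2\beta(P_{\p}\Lambda|_{\p}-1)\to0$. Differentiate again, using
(\ref{resc}), the formula for $P_{\p}'$ and Proposition \ref{decouple}. This
gives
$$\beta''=\beta'\beta^{-1}\beta'+2\ric(\gamma)|_{\p}
-\big(m-1+\tfrac12\tr(\beta^{-1}\beta')\big)(2\beta+\beta')
+O(e^{-\delta\tau}).$$
In particular $\beta''$ is bounded, so $(\beta-\bar\beta)'=O(e^{-\tau/2})$ by
(\ref{avg}) and interpolation. Average the equation over $T$ and use
(\ref{base}). In terms of
$$\Xi=\tfrac12\bar\beta^{-1}\bar\beta',\qquad
\mathcal G=\bar\beta^{-1}\ric(\bar\beta)-(m-1),$$
both of which tend to zero, the result is
\begin{equation}\label{damped}
\Xi'+(m-1+\tr\Xi)\,\Xi+(\tr\Xi)\,I=\mathcal G+O(e^{-\delta\tau}).
\end{equation}

This is a damped gradient system, and we finish by the method of Haraux and
Jendoubi \cite{HJ}. The function
$\mathcal F=S_{\p}(\bar\beta)+(m-1)\log\det\bar\beta$ is analytic on the space
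of $\ad\h$-invariant inner products, and has gradient $-\mathcal G$. Thus
$\mathcal F'=-2\tr(\mathcal G\Xi)$. Put
$$\mathcal E=\mathcal F+|\Xi|^2-\eta\tr(\mathcal G\Xi)+Ae^{-2\delta\tau},
\qquad u=|\Xi|+|\mathcal G|+e^{-\delta\tau}.$$
The curve $\bar\beta$ stays in a compact set, so $|\mathcal G'|\leq C|\Xi|$. If
$\eta>0$ is small and $A$ is large, (\ref{damped}) gives
$\mathcal E'\leq-u^2/C$ for large $\tau$. Hence $\mathcal E$ decreases to a
limit $\mathcal E_\infty$. The limit set of $\bar\beta$ is compact and consists
of critical points of $\mathcal F$ with value $\mathcal E_\infty$.

By the {\L}ojasiewicz gradient inequality \cite{Lo}, there is
$\theta\in(0,\frac12]$ such that
$|\mathcal F-\mathcal E_\infty|^{1-\theta}\leq C|\mathcal G|$ near this set. So
$(\mathcal E-\mathcal E_\infty)^{1-\theta}\leq Cu$, and
$$u\leq-C\big((\mathcal E-\mathcal E_\infty)^\theta\big)'.$$
Thus $|\Xi|$ is integrable, and $\bar\beta$ converges to some $\beta_\infty$
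with $\ric(\beta_\infty)=(m-1)\beta_\infty$. By (\ref{avg}), $\beta$ has the
same limit, which is therefore $\Ad_K$-invariant as well.

Together with Proposition \ref{fibre}, this shows that
$(\af,g_{\af},\beta_\infty)$ is a conical datum and that
$|\bar g-\bar g_\infty|_{\bar g_\infty}\to0$. The datum is unique, because $\af$
is the set of vectors of bounded length and the other two items are limits. The
curvature decay was proved in Proposition \ref{decay}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
If $M$ were compact, its Killing fields would be parallel and $M$ would be flat.
If $M/G=\R$, the splitting theorem would make the orbits Ricci-flat, hence flat.
So $M/G=[0,\infty)$, and the principal orbits form a Ricci-flat end.

If they were tori, then $vL$ would be constant and $\ddot v=0$. Smoothness at
$t=0$ would force either $L=0$ or $tL$ to be a constant projection of rank one.
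In both cases $M$ would be flat. So Theorem \ref{main} applies, and (1), (2) and
(4) are immediate.

For (3), note that $T$ acts isometrically on the right on
$(G/K_0,\beta_\infty+t^{-2}g_{\af})$. The diameter of its orbits tends to zero,
since $\exp\af$ is dense in $T$. So the links of the model converge to $G/KT$
with the quotient metric induced by $\beta_\infty$. The rescalings of $M$
converge to the cone over this space.
\end{proof}

\section{\bf Existence of Ends}

\begin{proof}[Proof of Theorem \ref{converse}]
Fix a conical datum. Let $\hat K$ be the group of all elements of $G$ whose
adjoint action preserves $\kf$, $\af$, $g_{\af}$ and $\beta_\infty$. It is
compact and contains $K$ and $T$. We look for a solution invariant under
$\Ad_{\hat K}$.

Let $J$ be the projection of $\m$ onto $\af$ along $\p$. Put $\epsilon=1/t$ and
$D=tJ+(1-J)$, and set $\tilde\gamma=D^*\gamma$, $\tilde\Lambda=D^{-1}\Lambda D$
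and $\tilde\rho=D^{-1}\rho D$. The first equation of (\ref{RF}) becomes
\begin{gather*}
\tilde\gamma'=2\tilde\gamma(\tilde\Lambda-1)+\tilde\gamma(J\cdot,\cdot)
+\tilde\gamma(\cdot,J\cdot),\\
\tilde\Lambda'=\tilde\rho-(h-1)\tilde\Lambda+[\tilde\Lambda,J],\qquad
\epsilon'=-\epsilon.
\end{gather*}

The formula in Lemma \ref{scal} is algebraic, so it applies here. For
$T$-invariant metrics we have $Z_a\cdot\beta=0$ and $[Z_a,V_b]=0$. Hence $S$
extends to an analytic function of $(\tilde\gamma,\epsilon)$ across
$\epsilon=0$, where it equals $S_{\p}(\beta)+O(|V|^2)$. The tensor $\tilde\rho$
is minus its gradient, so we have an analytic autonomous system. The point
$$\tilde\gamma=\beta_\infty+g_{\af},\qquad \tilde\Lambda=1-J,\qquad \epsilon=0$$
is an equilibrium, because there $\tilde\rho=(m-1)(1-J)$.

We must also impose the other two equations in (\ref{RF}). Given the first
equation, the second says that $\mathcal C:=h^2-\tr\tilde\Lambda^2-S$ vanishes.
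The linear form in the third is $\hat K$-invariant and vanishes on
$\hat\kf\cap\m$. So it is enough to test it on the space $W$ of $\hat K$-fixed
vectors in $\m$ orthogonal to $\hat\kf$. Such vectors commute with $\af$, so the
third equation reads $\mathcal J_X:=\tr(\tilde\Lambda\ad X)=0$ for $X\in W$. A
direct calculation gives
$$\mathcal C'=-2(h-1)\mathcal C,\qquad \mathcal J_X'=-(h-1)\mathcal J_X$$
for $\epsilon>0$, and by analyticity these hold for all $\epsilon$. So the
common zero set $\mathcal Z$ of $\mathcal C$ and the $\mathcal J_X$ is
invariant. It contains the equilibrium.

At the equilibrium, varying $\tilde\Lambda$ in the direction $1-J$ changes
$\mathcal C$ at the rate $2m(m-1)\neq0$ and does not change $\mathcal J$. The
map $X\mapsto X\cdot\beta_\infty$ is injective on $W$, by the definition of
$\hat K$, and its values are $\hat K$-invariant. Varying $\tilde\Lambda$ in
these directions shows that the differentials of $\mathcal C$ and of the
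components of $\mathcal J$ are independent, already in the variable
$\tilde\Lambda$. So near the equilibrium $\mathcal Z$ is a manifold, on which
$d\epsilon\neq0$.

Since $\epsilon'=-\epsilon$, the covector $d\epsilon$ does not vanish on the
stable subspace of the linearised flow on $\mathcal Z$. The stable manifold
theorem now provides a trajectory in $\mathcal Z$ with $\epsilon>0$ which
converges to the equilibrium. After a translation of $t$, this is a Ricci-flat
end with the prescribed datum.
\end{proof}

\section{\bf Application to Orbits with Multiplicities}

We close with two families of principal orbits from the study of
superpotentials. In both, equivalent summands occur in the isotropy
representation, and the invariant metrics need not be diagonal.

\medskip
\noindent{\bf A. The Aloff-Wallach spaces.}

Let $G/K=N_{k,l}={\rm SU}(3)/{\rm U}(1)_{kl}$. We include the exceptional spaces
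$N_{1,-1}$ and $N_{1,1}$ discussed in \cite{DW3}, whose invariant metrics depend
on $6$ and $10$ parameters. Since $\h$ is abelian, either $\af=0$ or $\h$ is a
Cartan subalgebra. So every complete invariant Ricci-flat metric with this
principal orbit is of one of two kinds.
\begin{enumerate}
\item It has volume growth $R^8$ and is asymptotic to the cone over an invariant
Einstein metric on $N_{k,l}$.
\item It has volume growth $R^7$ and is asymptotic to a circle bundle, with
fibres of constant length, over the cone on the flag manifold. The flag manifold
carries its normal metric or one of its three invariant K\"ahler-Einstein
metrics.
\end{enumerate}
This holds whether or not the metric has holonomy ${\rm Spin}(7)$ or solves a
first order subsystem. By Theorem \ref{converse}, all these models occur for
ends.

\medskip
\noindent{\bf B. The orbit $S^3\times S^3$.}

Let $G={\rm SU}(2)\times{\rm SU}(2)$ and let $K$ be finite, so that up to $21$
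functions are involved. Here $\dim\af\leq2$, and a complete invariant Ricci-flat
metric has volume growth $R^7$, $R^6$ or $R^5$. In the first case it is
asymptotically conical. In the second, the base of the cone is locally an
Einstein quotient of $S^3\times S^3$ by a one-parameter subgroup, whose slope
may be irrational. In the third, the metric is asymptotic, up to a finite cover,
to a bundle of flat two-tori over the cone on $S^2\times S^2$. The AC and ALC
metrics of holonomy $G_2$ in \cite{BGGG} and \cite{FHN1} belong to the first two
cases.

\end{document}
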